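# The chromatic number of the hyperbolic plane grows like d/log d

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\chi(\mathbb H^2,d)$ be the least number of colours in a colouring of the hyperbolic plane in which points at distance exactly $d$ have different colours. We prove that $\chi(\mathbb H^2,d)=\Theta(d/\log d)$ as $d\to\infty$, with no regularity assumption on the colour classes. This settles the question of whether $\chi(\mathbb H^2,d)$ is bounded. The same order of growth holds in every fixed dimension. We also prove that $\chi(\mathbb H^2,d)\ge5$ for every $d>0$.

## 1. Introduction

Let $\mathbb H^n$ be hyperbolic space of curvature $-1$. Call two points *adjacent* if their distance is $d$, and let $\chi(\mathbb H^n,d)$ be the chromatic number of this graph. Write $\chi_m(\mathbb H^n,d)$ when the colour classes must be measurable. We work in ZFC.

The problem of determining $\chi(\mathbb H^2,d)$ was posed by Kahle on MathOverflow in 2012 and studied by Kloeckner [11], who asked whether it grows with $d$. To our knowledge, the best previous results are the following.

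- $\chi(\mathbb H^2,d)\ge4$ for all $d$, by the Moser spindle [11].
- $\chi(\mathbb H^2,d)\ge5$ for a particular $d\approx1.375$ (Exoo and Ismailescu [8]).
- $\chi_m(\mathbb H^2,d)\ge6$ for large $d$ (DeCorte and Golubev [6]). They ask whether $\chi_m(\mathbb H^2,d)\to\infty$.
- $\chi(\mathbb H^2,d)\le5(\lceil d/\log4\rceil+1)$ for large $d$ (Parlier and Petit [14], improving [11]).

We determine the order of growth, improving both the lower and the upper bound.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every fixed $n\ge2$, as $d\to\infty$,*
$$c\,\frac d{\log d}\le\chi(\mathbb H^n,d)\le\chi_m(\mathbb H^n,d)\le(n-1+o(1))\frac d{\log d}.$$

**Theorem 2.** *$\chi(\mathbb H^2,d)\ge5$ for every $d>0$.*

Both lower bounds use the following transfer theorem.

**Theorem 3.** *For all $d>0$ and $k\in\mathbb N$, we have $\chi(\mathbb H^2,d)\le k$ if and only if $k$ independent Borel sets cover $\mathbb H^2$ up to a null set.*

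By the de Bruijn–Erdős theorem [5], the lower bounds are attained by finite subgraphs. Our proof does not exhibit them.

### Method and credits

Our proof of Theorem 3 resembles the two-step strategy by which Cherkashin and Voronov [3] proved Simmons' conjecture on spheres. First, replace the colour of a point by the colours that accumulate at it. Second, use a nonvanishing Jacobian to show that a configuration survives when its pendant vertices are perturbed. In our proof, accumulation is measured by a projection in Hilbert space instead of by closure. The Jacobian condition is inequality (2) below.

The outline of the transfer (average over an amenable group, project to the continuous part, take a sample) comes from OpenAI's proof that the Euclidean plane is not five-colourable [13]. For other Euclidean transfer results see Davies [4] and Koshelev, Kupavskii and Voronov [12]. We use no theorem from these papers. The isometry group of $\mathbb H^2$ is not amenable, so we work with the affine subgroup and must do without rotations. Proposition 6 makes this possible.

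The order $d/\log d$ was found for regular trees by Bousquet, Esperet, Harutyunyan and de Joannis de Verclos [2]. Our upper bound adapts their greedy colouring. Our lower bound shares their observation that each pair of heights imposes a constraint at one scale. It also uses pigeonholing over scales in the spirit of Bourgain [1]. Theorem 2 combines Theorem 3 with Falconer's method [9], whose applicability to measurable colourings of $\mathbb H^2$ was noted in [6].

## 2. Coordinates and stability

Put $\ell=d/\log4$. Let $(x,u)\in\mathbb R^{n-1}\times\mathbb R$ denote the point $(\sqrt{2\cosh d}\;x,\,4^u)$ of the upper half-space. By the usual distance formula, $(x,u)$ and $(x',v)$ are adjacent exactly when $|u-v|\le\ell$ and
$$|x-x'|=F(u,v):=2^{u+v}q(u-v),\qquad q(t)=\sqrt{1-\frac{\cosh(t\log4)}{\cosh d}}.\tag{1}$$
From now on, except in Section 5, the dimension is two and $n$ is a free index.

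On $(-\ell,\ell)$ the function $q$ is the square root of a positive concave function, so it is concave. Hence
$$\partial_u\partial_vF=2^{u+v}\big((\log2)^2q-q''\big)(u-v)\ge(\log2)^2F>0\qquad(|u-v|<\ell).\tag{2}$$

This is a stability condition of the kind used in [3]. The equations $x+F(u,v_i)=x_i$, $i=1,2$, join a vertex $(x,u)$ to two pendant vertices $(x_i,v_i)$. By (2), their Jacobian in $(x,u)$ is nonzero whenever $v_1\ne v_2$.

Identify $\mathbb H^2$ with the affine group $G$, with multiplication
$$(x,u)(x',u')=(x+4^ux',\,u+u').$$
Left translations are isometries. For $|t|<\ell$ put $s_t=(F(0,t),t)$. Then
$$(x,u)s_t=(x+F(u,u+t),\,u+t).$$
The circle $S$ of radius $d$ about the identity is the closure of the set of all $s_t$ and $s_t^{-1}$.

We write $|\cdot|$ for Lebesgue measure in these coordinates. A Borel set $A\subset G$ is *almost independent* if
$$\{(g,t):\ |t|<\ell,\ g\in A,\ gs_t\in A\}$$
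is null. Let $A^*$ be the set of Lebesgue density points of $A$. It is Borel and differs from $A$ by a null set.

**Lemma 4.** *If $A$ is almost independent, then $A$ has density zero at every neighbour of a point of $A^*$. In particular, $A^*$ is independent.*

*Proof.* For compact $K$, the function $s\mapsto|A\cap As^{-1}\cap K|$ is continuous. So the set of $s$ for which $A\cap As^{-1}$ is null is closed. It is also symmetric, and contains $s_t$ for almost every $t$. Therefore it contains $S$.

Suppose $ps\in A^*$ with $s\in S$. Right translation is a diffeomorphism, so $p$ is a density point of $As^{-1}$. Hence $A$ has density zero at $p$. ∎

## 3. From arbitrary to measurable colourings

Unitary representations in this section are not assumed continuous. A vector $w$ is *continuous* if $g\mapsto\pi(g)w$ is norm-continuous. The continuous vectors form a closed invariant subspace, so the orthogonal projection $P$ onto it commutes with $\pi$. The next lemma is in the spirit of de Leeuw and Glicksberg [7].

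**Lemma 5.** *Let $\pi$ be a unitary representation of a topological group. For every vector $w$ and every neighbourhood $V$ of the identity, $Pw$ lies in the closed convex hull $K_V$ of $\pi(V)w$.*

*Proof.* Let $z_V$ be the point of least norm in $K_V$. Then
$$\|y-z_V\|^2\le\|y\|^2-\|z_V\|^2\qquad(y\in K_V).$$
As $V$ shrinks, the norms $\|z_V\|$ increase and stay bounded. So the net $z_V$ converges to some $z\in\bigcap_VK_V$.

If $V'V'\subset V$ and $g\in V'$, then $\pi(g)z\in K_V$. Hence
$$\|\pi(g)z-z\|\le2(\|z\|^2-\|z_V\|^2)^{1/2},$$
and $z$ is continuous. Finally, $z=Pz$ lies in the closed convex hull of $\pi(V)Pw$ for every $V$. Since $Pw$ is continuous, $z=Pw$. ∎

For a unitary representation $\pi$ of $G$ on $\mathcal H$, put $\varphi_w(t)=\langle\pi(s_t)w,w\rangle$.

**Proposition 6.** *If $Pw=0$, then for every nonempty open interval $J\subset(-\ell,\ell)$, the closed convex hull of $\varphi_w(J)$ contains $0$.*

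*Proof.* Assume $\|w\|\le1$. Write $T_x=\pi(x,0)$ and $D_u=\pi(0,u)$. Then $\pi(x,u)=T_xD_u$ and $D_uT_x=T_{4^ux}D_u$. Consequently, for every vector $a$,
$$\varphi_a(v-u)=\langle T_{F(u,v)}D_va,\,D_ua\rangle.\tag{3}$$

**Step 0: three spectral types.** Let $B$ be the compact group of all characters of the discrete group $\mathbb R$, with Haar probability measure $\lambda$. The continuous characters form a proper $\sigma$-compact subgroup $B_0$. Since $B$ is connected, $\lambda(B_0)=0$.

The spectral theorem gives Radon measures $\nu_{a,b}$ on $B$ with
$$\langle T_xa,b\rangle=\int\gamma(x)\,d\nu_{a,b}(\gamma).$$
Write $\nu_a=\nu_{a,a}$. For finitely many vectors $a_i$, the densities of the $\nu_{a_i,a_j}$ with respect to a dominating measure form a positive semidefinite matrix almost everywhere.

Say that a finite positive Radon measure on $B$ has

- type 1 if it is carried by $B_0$;
- type 2 if it is absolutely continuous with respect to $\lambda$;
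- type 3 if it is singular to $\lambda$ and vanishes on $B_0$.

Lebesgue decomposition gives $\mathcal H=\mathcal H_1\oplus\mathcal H_2\oplus\mathcal H_3$, where $\mathcal H_i$ consists of the $a$ with $\nu_a$ of type $i$. The measure $\nu_{D_ua}$ is the image of $\nu_a$ under the automorphism $\gamma\mapsto\gamma(4^{-u}\,\cdot)$, which preserves $B_0$ and $\lambda$. So each $\mathcal H_i$ is $G$-invariant. Writing $w=w_1+w_2+w_3$, we get
$$\varphi_w=\varphi_{w_1}+\varphi_{w_2}+\varphi_{w_3}.$$

**Step 1: type 1.** Vectors in $\mathcal H_1$ are continuous for $T$, by dominated convergence. A vector in $\mathcal H_1$ that is also continuous for $D$ is therefore continuous for $G$, and so is orthogonal to $w$. Thus $w_1$ is orthogonal to all $D$-continuous vectors of $\mathcal H_1$.

**Step 2: type 2.** Let $u_1,\dots,u_n$ be distinct and $v_1,\dots,v_n$ be distinct, with all $|u_i-v_j|<\ell$. We claim that, uniformly in these choices,
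$$n^{-2}\sum_{i,j}\varphi_{w_2}(v_j-u_i)\to0\qquad(n\to\infty).\tag{4}$$

Approximating $w_2$ in norm by spectral projections of it, we may assume $\nu_{w_2}\le M\lambda$ for some $M$. The same bound then holds for every $\nu_{D_uw_2}$.

Let $K_\gamma$ be the matrix $\big(\gamma(F(u_i,v_j))\big)_{i,j}$. For almost every $\gamma$, the spectral densities of the vectors $D_{u_i}w_2$ and $D_{v_j}w_2$ form the Gram matrix of vectors of squared norm at most $M$. So (3) gives
$$\Big|\sum_{i,j}\varphi_{w_2}(v_j-u_i)\Big|\le nM\int\|K_\gamma\|_{\rm op}\,d\lambda(\gamma).$$
By orthogonality of characters, $\int\operatorname{tr}\big((K_\gamma K_\gamma^*)^2\big)\,d\lambda$ counts the quadruples with
$$F(u_i,v_j)-F(u_{i'},v_j)-F(u_i,v_{j'})+F(u_{i'},v_{j'})=0.$$
By (2), this equation forces $i=i'$ or $j=j'$. Hence $\int\|K_\gamma\|_{\rm op}^4\,d\lambda\le2n^3$. The average in (4) therefore has modulus at most $M(2/n)^{1/4}$.

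**Step 3: type 3.** Let $\mathcal K$ be the space of half-densities $h\sqrt\sigma$, where $\sigma$ has type 3 and $h\in L^2(\sigma)$. Its inner product is
$$\langle h\sqrt\sigma,h'\sqrt{\sigma'}\rangle=\int h\,\overline{h'}\,\sqrt{\frac{d\sigma}{d\tau}\frac{d\sigma'}{d\tau}}\,d\tau,\qquad\tau=\sigma+\sigma',$$
and expressions at distance zero are identified. It is a Hilbert space, since any sequence in it lies in a single $L^2(\sigma)$.

The automorphisms in Step 0 induce a unitary representation $U$ of $\mathbb R$ on $\mathcal K$, with $U_t\sqrt{\nu_a}=\sqrt{\nu_{D_ta}}$ for $a\in\mathcal H_3$. Put $\zeta=\sqrt{\nu_{w_3}}$. Positive semidefiniteness of the spectral densities gives
$$|\varphi_{w_3}(t)|\le\langle U_t\zeta,\zeta\rangle.\tag{5}$$

We claim that $U$ has no nonzero continuous vector. Suppose $z=h\sqrt\sigma$ is continuous, and put $\sigma_z=|h|^2\sigma$. By Cauchy–Schwarz, $t\mapsto\sigma_{U_tz}$ is continuous in total variation. The Fourier transform of $\sigma_{U_tz}$ at $x$ is $\widehat{\sigma_z}(4^{-t}x)$. So $\widehat{\sigma_z}$ is continuous on $\mathbb R\setminus\{0\}$.

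A theorem of F. Riesz [15] states that a measurable positive definite function on $\mathbb R$ agrees almost everywhere with the Fourier transform of a finite positive measure on $\mathbb R$. Thus there is a measure $\sigma_0$ on $B_0$ with $\widehat{\sigma_z}=\widehat{\sigma_0}$ almost everywhere, and by continuity everywhere off $0$. Uniqueness of Fourier transforms on $B$ shows that $\sigma_z-\sigma_0$ is a multiple of $\lambda$. Since $\sigma_z$ has type 3, it is zero. This proves the claim.

**Step 4: a common average.** Fix $t_0\in J$ and $\eta>0$. Choose $\delta>0$ so that every $t$ with $|t-t_0|<2\delta$ lies in $J$ and satisfies
$$\|T_{-F(0,t)}w_1-T_{-F(0,t_0)}w_1\|<\eta.$$
Apply Lemma 5 to the vector $(w_1,\zeta)$ and the representation $D\oplus U$ on $\mathcal H_1\oplus\mathcal K$. By Steps 1 and 3, there is a finitely supported probability measure $\rho$ on $(-\delta,\delta)$ with
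$$\Big\|\sum_r\rho(r)D_rw_1\Big\|<\eta,\qquad\Big\|\sum_r\rho(r)U_r\zeta\Big\|<\eta.$$
Using $\varphi_{w_1}(t)=\langle D_tw_1,T_{-F(0,t)}w_1\rangle$ and (5), we obtain, whenever $|t-t_0|<\delta$,
$$\Big|\sum_r\rho(r)\varphi_{w_1}(t+r)\Big|\le2\eta,\qquad\Big|\sum_r\rho(r)\varphi_{w_3}(t+r)\Big|\le\eta.$$
Take distinct $a_1,\dots,a_n\in(0,\delta)$. Apply (4) with $u_i=a_i$ and $v_j=t_0+r+a_j$. For large $n$,
$$\Big|n^{-2}\sum_{i,j,r}\rho(r)\,\varphi_w(t_0+a_j-a_i+r)\Big|\le4\eta.$$
This is a convex combination of values of $\varphi_w$ on $J$, and $\eta$ was arbitrary. ∎

**Proof of Theorem 3.** Suppose the compact space $\Omega\subset\{1,\dots,k\}^G$ of proper colourings is nonempty. The group $G$ is solvable, hence amenable as a discrete group. So $\Omega$ carries a probability measure invariant under left translations. Let $\pi$ be the resulting representation on $L^2(\Omega)$.

Let $e_i$ be the indicator of the event that the identity has colour $i$. Then $\pi(g)e_i$ indicates that $g$ has colour $i$, so $\varphi_{e_i}=0$.

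Put $f_i=Pe_i$. Then $\sum_if_i=1$, and $f_i\ge0$ by Lemma 5. The function $\varphi_{f_i}$ is continuous and nonnegative, and it equals $-\varphi_{e_i-f_i}$. If it were positive somewhere, it would be bounded below by a positive constant on an interval, contradicting Proposition 6. Hence $\varphi_{f_i}=0$.

The map $g\mapsto\pi(g)f_i$ is continuous, so it has a jointly measurable version $\tilde f_i(g,\omega)\ge0$. (Approximate it uniformly within $2^{-j}$ by countably valued Borel maps, and take the pointwise upper limit.) By Fubini's theorem, there is an $\omega$ such that
$$\sum_i\tilde f_i(g,\omega)=1\ \text{ for a.e. }g,\qquad\tilde f_i(g,\omega)\tilde f_i(gs_t,\omega)=0\ \text{ for all }i\text{ and a.e. }(g,t).$$
The sets $A_i=\{g:\tilde f_i(g,\omega)>0\}$ are almost independent and cover almost all of $G$. By Lemma 4, the sets $A_i^*$ are as required.

Conversely, suppose the complement of a null set $Z$ is $k$-colourable. For each finite $V\subset G$, almost every $g$ satisfies $gV\cap Z=\varnothing$. So every finite subgraph is $k$-colourable, and [5] applies. ∎

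## 4. The lower bound in Theorem 1

In this section $C$ and $c$ denote positive absolute constants, and $d\ge3$. Put
$$N=\Big\lfloor\frac{d-1}{\log4}\Big\rfloor,\qquad t_*=2N+4,\qquad W=2^{t_*},\qquad\varepsilon=\frac1{100}.$$

**Proposition 7.** *Every almost independent set $A\subset[0,W)\times[0,N)$ satisfies $|A|\le CW\log(eN)$.*

By Theorem 3, this gives $\chi(\mathbb H^2,d)\ge N/(C\log(eN))$. Since $\mathbb H^2$ embeds isometrically in every higher-dimensional hyperbolic space, the lower bound in Theorem 1 follows.

The idea is that points at heights near $i$ and $j$ are adjacent at horizontal distance about $2^{i+j}$. To avoid such edges, $A$ must concentrate below that scale at one of the two heights (Lemma 8). At a given height this can happen at only a few scales (Lemma 9).

### 4.1. Well-spread sets contain an edge

For $|t|\le N$ we have $\cosh(t\log4)/\cosh d\le1/2$. So on this range $2^{-1/2}\le q\le1$, and the first three derivatives of $q$ are bounded by $C$.

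Fix integers $0\le i,j<N$. For $u,v\in[0,1]$ put
$$\Phi(u,v)=2^{-(i+j+6)}F(i+u,j+v).$$
By (1) and (2),
$$0\le\Phi\le\tfrac1{16},\qquad\Phi_{uv}\ge c,\qquad|\Phi_{uvv}|\le C.\tag{6}$$
For real functions on $[0,1)^2$, extended by zero, define
$$\Lambda(f,g)=\iiint f(x,u)\,g(x+\Phi(u,v),v)\,dx\,du\,dv.$$
Let $E_n$ denote averaging in $x$ over dyadic intervals of length $2^{-n}$.

**Lemma 8.** *There is an absolute constant $C_0>0$ with the following property. Let $p,p'$ be probability densities on $[0,1)$ bounded by $K$, and let $m\ge C_0\log(2K)$ be an integer. Let $f,g\ge0$ be bounded measurable functions on $[0,1)^2$, each of integral at least $1-\varepsilon$. Suppose that for all $n\ge0$,*
$$E_nf(x,u)\le e^{\varepsilon\lceil n/m\rceil}p(u),\qquad E_ng(x,v)\le e^{\varepsilon\lceil n/m\rceil}p'(v).$$
*Then $\Lambda(f,g)>0$.*

*Proof.* **Smoothing.** We use the standard argument for oscillatory integral operators (compare Hörmander [10]). Let $R_\xi$ be the operator on $L^2[0,1]$ with kernel $e^{2\pi i\xi\Phi(u,v)}$. The kernel of $R_\xi R_\xi^*$ is
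$$\int_0^1e^{2\pi i\xi\psi(v)}\,dv,\qquad\psi(v)=\Phi(u,v)-\Phi(u',v).$$
By (6), $|\psi'|\ge c|u-u'|$ and $|\psi''|\le C|u-u'|$. Integration by parts bounds the kernel by
$$C\min\{1,|\xi(u-u')|^{-1}\}\le C|\xi(u-u')|^{-1/2}.$$
Schur's test gives $\|R_\xi\|\le C(1+|\xi|)^{-1/4}$. By Plancherel's theorem in $x$,
$$|\Lambda(h,h')|\le C\|h\|_*\|h'\|_*,\qquad\text{where }\ \|h\|_*^2=\iint(1+|\xi|)^{-1/4}|\hat h(\xi,u)|^2\,d\xi\,du.\tag{7}$$

**Fine scales.** If $E_nh=0$, the primitive $H$ of $h$ in $x$ vanishes at all multiples of $2^{-n}$. Hence $\|H\|_2\le2^{-n}\|h\|_2$. Since
$$(1+|\xi|)^{-1/4}\le2^{-n/4}(1+4^n\xi^{-2}),$$
it follows that $\|h\|_*\le C2^{-n/8}\|h\|_2$.

The hypothesis with $n=0$ gives $\int f\le1$. Therefore
$$\|E_{n+1}f-E_nf\|_2^2\le\|E_{n+1}f\|_2^2\le Ke^{\varepsilon(n+1)}.$$
Summing over $n\ge m$,
$$\|f-E_mf\|_*\le C\sqrt K\sum_{n\ge m}2^{-n/8}e^{\varepsilon n/2}\le C\sqrt K\,2^{-m/10}.$$
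Also $\|E_mf\|_*\le\|E_mf\|_2\le\sqrt{2K}$. The same bounds hold for $g$, so (7) gives
$$|\Lambda(f,g)-\Lambda(E_mf,E_mg)|\le CK2^{-m/10}\le\tfrac14$$
when $C_0$ is large enough.

**Main term.** On $[0,1)^2$ put $a(x,u)=e^\varepsilon p(u)$ and $b(x,v)=e^\varepsilon p'(v)$. The functions $a-E_mf$ and $b-E_mg$ are nonnegative, with integrals at most $e^\varepsilon-1+\varepsilon$. Hence
$$\begin{aligned}\Lambda(E_mf,E_mg)&\ge\Lambda(a,b)-\Lambda(a-E_mf,b)-\Lambda(a,b-E_mg)\\&\ge\tfrac{15}{16}-2e^\varepsilon(e^\varepsilon-1+\varepsilon)>\tfrac12.\end{aligned}$$
Thus $\Lambda(f,g)>1/4$. ∎

### 4.2. Few scales are bad

Let $A\subset[0,W)\times[0,N)$ be any Borel set of positive measure, with sections $A_u=\{x:(x,u)\in A\}$. For an integer $t\le t_*$, let $Q_t(x)$ be the dyadic interval of length $2^t$ containing $x$, and put
$$M_t(x,u)=2^{-t}|A_u\cap Q_t(x)|.$$
Fix an integer $m\ge1$. Call $(x,u)\in A$ *bad at scale $t$* if
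$$M_{t-n}(x,u)>e^{\varepsilon\lceil n/m\rceil}M_t(x,u)\quad\text{for some }n\ge1.$$
Let $b(x,u)$ be the number of scales $t\in\{0,\dots,t_*\}$ at which $(x,u)$ is bad.

**Lemma 9.** $\displaystyle\int_Ab\le Cm\,|A|\log\frac{eNW}{|A|}$.

*Proof.* Fix $u$ with $\alpha=|A_u|/W>0$. For integers $r\ge0$ put $a_r=e^{-r\varepsilon/2}$. Let $U_r(x)$ be the number of upcrossings of $[a_{r+1},a_r]$ by the sequence $M_{t_*},M_{t_*-1},\dots$. An upcrossing is a passage from a value $\le a_{r+1}$ to a later value $\ge a_r$.

Take the largest bad scale $t$ of $(x,u)$, with witness $n$. Between scales $t$ and $t-n$, the sequence upcrosses at least $2\lceil n/m\rceil-1\ge n/m$ of the intervals $[a_{r+1},a_r]$. Discard the $n$ scales $t,\dots,t-n+1$, and repeat with the largest remaining bad scale. This shows that
$$b(x,u)\le m\sum_rU_r(x).$$

Suppose $A_u$ has density $M>0$ in a dyadic interval $Q$. The dyadic subintervals of $Q$ in which it has density at most $a$ together contain at most a fraction $a/M$ of $A_u\cap Q$. This follows by summing over the maximal such subintervals.

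Now choose $x$ uniformly in $A_u$. Apply this observation first to $[0,W)$, and then to the disjoint dyadic intervals at which the $j$-th upcrossing is completed. We get
$$\mathbb P(U_r\ge1)\le\min\{1,a_{r+1}/\alpha\},\qquad\mathbb P(U_r\ge j+1)\le e^{-\varepsilon/2}\,\mathbb P(U_r\ge j)\quad(j\ge1).$$
So $\sum_r\mathbb EU_r\le C\log(e/\alpha)$, and
$$\int_{A_u}b\,dx\le CmW\alpha\log(e/\alpha).$$
Integrate over $u$, using the concavity of $\alpha\mapsto\alpha\log(e/\alpha)$. ∎

### 4.3. Proof of Proposition 7

Put $J_i=[i,i+1)$, and call the sets $A\cap(\{x\}\times J_i)$ *fibres*. For each integer $s\ge0$, let $A^s$ be the union of the fibres whose length lies in $(2^{-s-1},2^{-s}]$. These Borel sets are almost independent and partition $A$ up to a null set. Put $\mu_s=|A^s|/W$. We shall prove that, when $\mu_s>0$,
$$\mu_s\le C(s+1)2^{-s}\log(eN/\mu_s).\tag{8}$$
Then either $\mu_s\le2^{-s}$ or $\mu_s\le C(s+1)2^{-s}(\log(eN)+s)$. Summing over $s$ proves the proposition.

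Fix $s$ and replace $A$ by $A^s$. Put $\beta=2^{-s}$, $K=2/\beta$ and $m=\lceil C_0\log(2K)\rceil\le C(s+1)$. Define bad points using this $A$ and this $m$. For a dyadic interval $Q\subset[0,W)$ of length $2^t\ge1$, call the pair $(Q,i)$ *bad* if more than an $\varepsilon$-fraction of $A\cap(Q\times J_i)$ is bad at scale $t$.

**Claim.** *Let $|Q|=2^t$ with $t=i+j+6$. If $A\cap(Q\times J_i)$ and $A\cap(Q\times J_j)$ both have positive measure, then $(Q,i)$ or $(Q,j)$ is bad.*

Suppose neither is bad. Rescale $Q\times J_i$ to $[0,1)^2$, and let $A'$ be the image of $A\cap(Q\times J_i)$. Put $p(u)=|A'_u|/|A'|$. Every nonempty fibre has length greater than $\beta/2$, so $|A'|\ge(\beta/2)|A'_u|$. Thus $p$ is a probability density bounded by $K$.

Let $f$ equal $1/|A'|$ at the points of $A'$ that are not bad at scale $t$, and zero elsewhere. Then $\int f\ge1-\varepsilon$. Fix $u$ and a dyadic interval of length $2^{-n}$. Either $f(\cdot,u)$ vanishes on this interval, or the interval contains a point that is not bad. In both cases $E_nf\le e^{\varepsilon\lceil n/m\rceil}p(u)$ there.

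Define $g$ and $p'$ from $Q\times J_j$ in the same way. Lemma 8 gives $\Lambda(f,g)>0$. This contradicts almost independence and proves the claim.

Let $I(x)$ be the set of $i$ for which the fibre over $x$ in $J_i$ is nonempty. For almost every $x$, all the sets $A\cap(Q_t(x)\times J_i)$ with $i\in I(x)$ have positive measure. Apply the claim to each ordered pair from $I(x)$. For fixed $i$, different $j$ give different scales, so
$$(\#I(x))^2\le2\sum_{i\in I(x)}\#\{0\le t\le t_*:(Q_t(x),i)\text{ is bad}\}.$$
Multiply by $\beta/2$, integrate over $x$, and apply Lemma 9:
$$\frac\beta2\int_0^W(\#I)^2\,dx\le2\sum_{(Q,i)\text{ bad}}|A\cap(Q\times J_i)|\le\frac2\varepsilon\int_Ab\le CmW\mu_s\log\frac{eN}{\mu_s}.$$
On the other hand, $\int_0^W\#I\,dx\ge W\mu_s/\beta$. By Cauchy–Schwarz, the left side above is at least $W\mu_s^2/(2\beta)$. This proves (8). ∎

## 5. The upper bound in Theorem 1

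Fix the dimension $n\ge2$. Let $L$ be the largest integer with $4^{(n-1)L}\le d/(\log d)^2$. Take $d$ so large that $2^L>12n$ and $L\le N$.

For $j\in\mathbb Z$, let *band $j$* be the set where $jL\le u<(j+1)L$. Put $w_j=4^{jL}/(2n)$. Cut band $j$ into half-open *blocks*, using the grid $w_j(\mathbb Z+\frac12)$ in each horizontal coordinate. Two points of one block satisfy
$$|x-x'|\le\sqrt{n-1}\,w_j<4^{jL}/\sqrt2\le F(u,v).$$
So blocks are independent.

Fix a block in band $j$. We count the blocks in bands $j+l$, $l\ge0$, that contain a neighbour of one of its points. Only $l\le\ell/L+1$ can occur, and between these bands $F\le2^{(2j+l+2)L}$. So each horizontal coordinate of a neighbour lies in an interval $I_l$ of length $3\cdot2^{(2j+l+2)L}$, concentric with the corresponding side of the block. We have
$$|I_l|/w_{j+l}=6n\,2^{(2-l)L}.$$
The values $l\le2$ therefore contribute $O_n(4^{(n-1)L})$ blocks.

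For $l\ge3$, the interval $I_l$ meets at most two grid cells. It meets only one unless it contains a grid point of band $j+l$. Suppose this happens, in the same coordinate, for both $l$ and some $l'>l$. Both grid points lie in $I_{l'}$. They are at least $w_{j+l}/2$ apart, because $w_{j+l'}(\mathbb Z+\frac12)\subset w_{j+l}\mathbb Z$. Hence
$$2^{(2l-l'-2)L}\le12n<2^L,$$
which gives $l'-2\ge2(l-2)$. So there are only $O_n(\log d)$ such exceptional values of $l$.

The total count is at most
$$\Delta=\frac\ell L+O_n\big(4^{(n-1)L}+\log d\big)=(n-1+o(1))\frac d{\log d}.$$
In any finite set of blocks, a block in the lowest band is adjacent to at most $\Delta$ of the others. Greedy colouring and compactness give a proper colouring of all blocks with at most $\Delta+1$ colours. There are countably many blocks, so the colour classes are Borel. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

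Suppose $\chi(\mathbb H^2,d)\le4$. Theorem 3 gives disjoint independent Borel sets $A_1,\dots,A_4$ covering almost everything. Give the points of $A_i^*$ colour $i$. By Lemma 4, this properly colours the complement of a Borel null set $Z$. The first three steps below follow Falconer [9].

**The set $Z$ is nonempty.** Say $|A_1|>0$. Its complement also has positive measure, since $A_1$ is independent. By continuity, $A_1$ has density exactly $1/2$ in some closed coordinate square. By sliding a square of half the side inside it, we find a smaller square with the same property, and so on. At the common point of these squares, both $A_1$ and its complement have positive upper density. That point lies in $Z$.

**A good centre.** Let $h$ be the altitude of an equilateral triangle of side $d$. We claim that for some $p\in Z$, the circles of radii $d$ and $2h$ about $p$ both meet $Z$ in length zero.

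Otherwise, consider the random walk that picks one of the two radii at random and moves to a uniform point of that circle. Started in $Z$, it is in $Z$ after two steps with positive probability. But its two-step distribution is absolutely continuous, by rotational symmetry and the law of cosines. This is a contradiction.

**Two circles are two-coloured.** Since $p\in Z$, at least two of the sets, say $A_1$ and $A_2$, have positive upper density at $p$. By Lemma 4, almost every point of the circle of radius $d$ about $p$ has colour 3 or 4.

Take a rhombus made of two equilateral triangles of side $d$, with one tip at $p$, and rotate it about $p$. Its other tip shows that almost every point of the circle of radius $2h$ has colour 1 or 2.

Let $\theta$ and $\theta'$ be the angles subtended at $p$ by a chord of length $d$ in the first and second circle. Rotation by this angle exchanges the two colours almost everywhere. Encode the colours by $\pm1$ and consider a nonzero Fourier coefficient. Some integer power of $e^{i\theta}$ must equal $-1$, and likewise for $e^{i\theta'}$. So both are roots of unity of even order.

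**This is impossible.** Put $\kappa=\cosh d$ and $\tau=2\cos\theta$. Hyperbolic trigonometry gives
$$\tau=\frac{2\kappa}{\kappa+1},\qquad\cosh h=\frac{\cosh d}{\cosh(d/2)},\qquad\sin\frac{\theta'}2=\frac{\sinh(d/2)}{\sinh2h}.$$
Therefore
$$X:=2-2\cos\theta'=\frac{(\kappa+1)^2}{4\kappa^2(2\kappa+1)}=\frac{2-\tau}{\tau^2(2+\tau)}.$$
Since $e^{i\theta'}$ is a root of unity, $X$ is an algebraic integer whose conjugates all lie in $[0,4]$. Let $r$ be the order of $e^{i\theta}$. It is even, and $r\ge8$ because $0<\theta<\pi/3$. There are three cases.

- *$r=8$.* Then $\tau=\sqrt2$ and $X=\frac32-\sqrt2$, which is not an algebraic integer.
- *$r\in\{10,14,18,22\}$.* Then $\eta=-e^{i\theta}$ has odd prime power order. So $2+\tau=(1-\eta)(1-\bar\eta)$ has odd norm greater than 1. This contradicts the identity $(2+\tau)(1+\tau^2X)=4$.
- *All other $r$.* Take $j=r/2-1$ if $4\mid r$, and $j=r/2-2$ otherwise. Then $j$ is coprime to $r$, and the conjugate $2\cos(2\pi j/r)$ of $\tau$ equals $-y$ for some $y\in[\sqrt3,2)$. The corresponding conjugate of $X$ is
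$$\frac{2+y}{y^2(2-y)}\ge\frac{2+\sqrt3}{3(2-\sqrt3)}>4.$$

Each case gives a contradiction. ∎
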